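\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}

\title{Condensation into a single droplet and cutoff for the
generalized Becker-D\"oring process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Above a critical density $\rho_s$, solutions of the generalized
Becker-D\"oring equations lose their excess mass in the limit of large
times. We determine what becomes of this mass in the underlying particle
system, in a volume $n$ and at density $\rho>\rho_s$. From every initial
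state it gathers into a single macroscopic droplet, and the system reaches
equilibrium with a cutoff at an explicit time
$t_n=\mathrm{const}\cdot((\rho-\rho_s)n)^{\nu}\log n$, where $1/\nu$ is the
Lifshitz-Slyozov exponent. Starting from monomers, the excess mass is
carried at time $t$ by clusters of size $t^{1/\nu}$, up to logarithms,
until that size is of the order of the whole system. The main tool is a
repulsion estimate for pairs of droplets in which the influence of the
vapor cancels.
\end{abstract}

\section{Introduction}

The kinetic theory of condensation describes a vapor by the densities
$c_k$ of its clusters of $k$ particles. In the model of Becker and
D\"oring \cite{BD35}, given its density-conserving form by Penrose and
Lebowitz \cite{PL79}, clusters gain and lose one particle at a time. If
pieces of up to $N$ particles may be exchanged, one obtains the generalized
Becker-D\"oring equations
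\begin{equation}\label{eq:gBD}
 \dot c_k=\frac12\sum_{j=1}^{k-1}W_{j,k-j}-\sum_{j=1}^\infty W_{jk},
 \qquad W_{jk}:=a_{jk}c_jc_k-b_{jk}c_{j+k},
\end{equation}
where the symmetric coefficients $a_{jk},b_{jk}$ vanish for
$\min\{j,k\}>N$.

Under detailed balance these equations have a critical density $\rho_s$. A
solution of density $\rho\le\rho_s$ tends to the equilibrium of the same
density. A solution of density $\rho>\rho_s$ tends, componentwise, to the
equilibrium of density $\rho_s$, and the difference $\rho-\rho_s$ escapes
to infinite sizes. For $N=1$ this is due to Ball, Carr and Penrose
\cite{BCP86,BC88}. For general $N$ it was proved for restricted data in
\cite{CdC94,dC98} and for arbitrary data by Ca\~nizo \cite{C05}, who later
treated a class of full coagulation-fragmentation systems \cite{C07}. The
escaping mass is expected to coarsen according to the theory of Lifshitz,
Slyozov and Wagner \cite{LS61,W61}. The connection was made formally in
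\cite{P97} and rigorously, as a scaling limit for suitably prepared data,
in \cite{N03,S19}.

The interest of these theorems lies in their reading as a phase
transition, in which the lost mass is the new phase. Equations
\eqref{eq:gBD} cannot confirm this reading, since they contain no
macroscopic cluster. For that one has to go back to the finite system of
randomly merging and splitting clusters of which \eqref{eq:gBD} is the law
of large numbers; see \cite{HY17} for a survey. The two ends of its
evolution are understood. On bounded time intervals it follows the
deterministic equations \cite{J98,S18,HY19}. Its invariant measure is
explicit \cite{DGG99}, and Sun \cite{S24} has shown that above $\rho_s$ it
has one giant cluster (compare \cite{AL09}). We know of no result on the
passage from one to the other, which is the phase transition itself. For
the related zero-range process, cutoff is known in the mean-field case
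with nondecreasing rates \cite{MS19,HS20}, where large piles dissolve, and
the formation of a condensate has been described on a fixed finite set of
sites \cite{BJL17}.

The aim of this paper is to describe this passage for the generalized
Becker-D\"oring process, including the classical case $N=1$. We show that
the vapor saturates, that the excess mass then ripens at the
Lifshitz-Slyozov rate, and that in the end exactly one droplet is left. We
find the worst-case duration of the whole process, in the sense of total
variation mixing, with its exact constant. For the usual three-dimensional
diffusion-limited rates, with attachment $k^{1/3}$ and evaporation
$k^{1/3}(z_s+qk^{-1/3})$, it is
\[
 t_n=\frac{\rho-\rho_s}{2q}\,n\log n
\]
in a volume $n$. For a start from monomers we obtain the duration up to
powers of $\log n$. We do not treat $\rho\le\rho_s$ or $N=\infty$.

\section{Statement of the main results}

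Fix $\rho>0$. For a large integer $n$, the volume, put
$M:=\lfloor\rho n\rfloor$ and let $\Omega$ be the set of sequences
$\eta=\{\eta_k\}_{k\ge1}$ of nonnegative integers with $\sum k\eta_k=M$.
Here $\eta_k$ is the number of clusters of size $k$, and we write
$c_k:=\eta_k/n$.

\begin{dfn}
The generalized Becker-D\"oring process is the Markov chain $\eta(t)$ on
$\Omega$ with the following transitions. For $j<k$, two clusters of sizes
$j$ and $k$ are replaced by one of size $j+k$ at rate
$a_{jk}\eta_j\eta_k/n$, and the reverse happens at rate
$b_{jk}\eta_{j+k}$. For $j=k$ the rates are
$a_{jj}\eta_j(\eta_j-1)/(2n)$ and $b_{jj}\eta_{2j}/2$.
\end{dfn}

The first two hypotheses are the customary ones for \eqref{eq:gBD}.

\begin{hyp}[Generalized Becker-D\"oring]\label{hyp:N}
For some $N\ge1$, the symmetric coefficients $a_{jk},b_{jk}$ are positive
when $\min\{j,k\}\le N$ and zero otherwise.
\end{hyp}

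\begin{hyp}[Detailed balance]
There are numbers $Q_k>0$, with $Q_1=1$, such that
$a_{jk}Q_jQ_k=b_{jk}Q_{j+k}$ for all $j,k$.
\end{hyp}

The ratio $\beta_k:=Q_k/Q_{k+1}$ is the monomer density with which a
cluster of size $k$ is in balance. The next hypothesis is the
Gibbs-Thomson law for it.

\begin{hyp}[Surface tension]\label{hyp:beta}
The sequence $\beta_k$ decreases to a limit $z_s>0$, and for some
$\sigma>0$ and $0<\gamma<1$,
\[
 \beta_k-\beta_{k+1}\sim\gamma\sigma z_s\,k^{-1-\gamma}
 \quad\text{as }k\to\infty .
\]
\end{hyp}

\begin{hyp}[Growth and regularity]\label{hyp:a}
There is $\alpha$ with $0\le\alpha\le(1+\gamma)/2$ such that, for each
$j\le N$, the sequence $k\mapsto k^{-\alpha}a_{jk}$ has a limit
$\bar a_j>0$, its first differences are $O(k^{-1-\gamma})$ and its second
differences are $o(k^{-1-\gamma})$.
\end{hyp}

The critical equilibrium of \eqref{eq:gBD} is $q_k:=Q_kz_s^k$. It decays
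like a stretched exponential, so the critical density
$\rho_s:=\sum kq_k$ is finite. We assume from now on that
$m:=\rho-\rho_s>0$, and define
\begin{equation}\label{eq:tn}
 \nu:=1+\gamma-\alpha,\qquad B:=\sum_{j=1}^Nj^2\bar a_jq_j,\qquad
 t_n:=\frac{1-\gamma}{2\gamma\sigma B}\Big(\frac{mn}{2}\Big)^{\nu}\log n .
\end{equation}

\begin{rem}
For $N=1$, $a_{1k}=k^\alpha$ and
$b_{1,k-1}=k^\alpha(z_s+qk^{-\gamma})$ we have $\sigma B=q$. The
restriction on $\alpha$ admits the diffusion-limited and the
interface-limited exponents in three dimensions,
$(\alpha,\gamma)=(\frac13,\frac13)$ and $(\frac23,\frac13)$, and in two,
$(0,\frac12)$ and $(\frac12,\frac12)$. For any $N$ one may take the
Brownian kernel $(j^{1/3}+k^{1/3})(j^{-1/3}+k^{-1/3})$ with
$Q_k=\exp(C(k-k^{2/3}))$. The example $a_{jk}=C_1(j^\alpha+k^\alpha)$,
$Q_k=\exp(C_2(k-k^\delta))$ of \cite{C05} is covered when $0<\delta<1$ and
$1-\delta\le\alpha\le1-\delta/2$.
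\end{rem}

The chain is irreducible. By detailed balance it is reversible with
respect to the weights
\[
 \varpi(\eta):=\prod_{k\ge1}e^{-nq_k}\frac{(nq_k)^{\eta_k}}{\eta_k!},
\]
so its invariant law is $\pi:=\varpi/\varpi(\Omega)$. Let $P_t$ be the law
of $\eta(t)$, and
\[
 d_n(t):=\max_{\eta(0)\in\Omega}\|P_t-\pi\|_{\TV}.
\]
Limits are taken as $n\to\infty$. Our main result is the following.

\begin{thm}\label{thm:main}
Assume Hypotheses \ref{hyp:N}--\ref{hyp:a} and $\rho>\rho_s$, and let
$0<\e<1$.
\begin{enumerate}
\item We have $d_n((1+\e)t_n)\to0$. Uniformly in the initial state and in
$t\ge(1+\e)t_n$, with probability tending to one, $\eta(t)$ has one cluster
of size $(\rho-\rho_s)n+o(n)$ and all its other clusters have size
$O((\log n)^{1/(1-\gamma)})$.
\item We have $d_n((1-\e)t_n)\to1$. There are initial states for which,
with probability tending to one, two clusters of size at least
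$(\rho-\rho_s)n/3$ are present throughout $[0,(1-\e)t_n]$.
\end{enumerate}
\end{thm}

The second result describes the way there.

\begin{thm}\label{thm:LS}
Under the same hypotheses, let $X_0$ be the size of the largest initial
cluster.
\begin{enumerate}
\item There are $c,C>0$, independent of $n$ and of the initial state, such
that for all $t\ge0$
\[
 \E\sum_k\big(\sqrt{c_k(t)}-\sqrt{q_k}\big)^2
 \le C\big(1+t/X_0^{1-\alpha}\big)^{-c}+Cn^{-c}.
\]
\item Suppose that $X_0=n^{o(1)}$ and that $t=t(n)$ satisfies
$n^\theta\le t\le n^\nu$ for some $\theta>0$. With
$L_n:=(\log n)^{2/(1-\alpha)}$,
\[
 \sum_{t^{1/\nu}/L_n\le k\le t^{1/\nu}L_n}k\,c_k(t)\longrightarrow
 \rho-\rho_s\quad\text{in probability.}
\]
\end{enumerate}
\end{thm}

\begin{rem}
Start from monomers. By the first part, the critical equilibrium is reached
however $n$ and $t$ tend to infinity, and not only in the order
$n\to\infty$, $t\to\infty$ that corresponds to \cite{BCP86,C05}. By the
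second, there is still no macroscopic cluster at time $n^\nu L_n^{-2\nu}$.
By Theorem \ref{thm:main} there is exactly one at time $(1+\e)t_n$.
\end{rem}

\section{Proofs}

Hypotheses \ref{hyp:N}--\ref{hyp:a} and $\rho>\rho_s$ are in force, and $n$
is large. Constants $c,C>0$, and those implied by $\lesssim$ and $\asymp$,
do not depend on $n$, on time or on the state. We write $\cL$ for the
generator and $p(\eta,\eta')$ for the jump rates. The hypotheses give
$a_{jk}\asymp b_{jk}\asymp k^\alpha$ for $j\le N$, so the total jump rate
is $O(n)$. They also give
\begin{equation}\label{eq:q}
 \beta_k-z_s\sim\sigma z_sk^{-\gamma},\qquad
 e^{-Ck^{1-\gamma}}\le q_k\lesssim Q_k\beta_{k-1}^{k-1}
 \lesssim e^{-ck^{1-\gamma}}\quad(k\ge2).
\end{equation}
For the last bound, write
$Q_k\beta_{k-1}^{k-1}=\prod_{j<k}\beta_{k-1}/\beta_j$ and note that for
large $k$ the factors with $j\le k/2$ are at most $1-ck^{-\gamma}$.

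The free energy of a state is $U:=-\log\varpi$. By Stirling's formula, for
integers $j\ge0$ and $\lambda>0$,
\begin{equation}\label{eq:poi}
 (\sqrt j-\sqrt\lambda)^2\le-\log\frac{e^{-\lambda}\lambda^j}{j!}
 \lesssim(\sqrt j-\sqrt\lambda)^2\log\Big(e+\frac j\lambda\Big)+\log(1+j).
\end{equation}
Since $j!\le j^j$, the $k$-th term of $U$ is also
$\lesssim k^{1-\gamma}\eta_k+nq_k$. Hence
\begin{equation}\label{eq:U}
 \sum_k(\sqrt{c_k}-\sqrt{q_k})^2\le U/n\lesssim1 .
\end{equation}
For a law $P$ on $\Omega$ put $\Phi(P):=\sum P\log(P/\varpi)$ and
\[
 D(P):=\sum_{\{\eta,\eta'\}}\Big(\sqrt{P(\eta)p(\eta,\eta')}
 -\sqrt{P(\eta')p(\eta',\eta)}\Big)^2,
\]
the sum being over unordered pairs. We have $\varpi(\Omega)\le1$, and
$|\Omega|\le e^{C\sqrt n}$ by the classical bound on the number of
partitions. Together with reversibility and
$(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, this gives
\begin{equation}\label{eq:H}
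 0\le\Phi(P)\le\E_PU\le\Phi(P)+C\sqrt n,\qquad
 \frac{d}{dt}\Phi(P_t)\le-4D(P_t).
\end{equation}

The evolution has three stages, and we state a proposition for each. In
the first the vapor saturates.

\begin{prp}\label{prp:sat}
If the largest initial cluster has size $X_0$, then for all $t\ge0$
\[
 \E\,U(\eta(t))\lesssim n\big(1+t/X_0^{1-\alpha}\big)^{-c}+n^{1-c}.
\]
\end{prp}

For the second stage fix $\kappa$ with
$0<\kappa<\frac12\min\{\gamma,1-\gamma\}$, on which constants may depend,
and put $r:=\lceil n^{\kappa/40}\rceil$. A cluster of size above $2N$ only
gains or loses pieces of size at most $N$, so it can be followed in time.
Let $A\in\{1,2\}$ and $R:=Ar$. We call \emph{droplets} the clusters whose
size at time $0$ exceeds $R$. A droplet \emph{dies}, once and for all, when
its size becomes at most $R$. Let $K(t)$ be the number of living droplets.
Let $T^*$ be the first time at which either $U>2An^{1-\kappa}$ or a cluster
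that is not a living droplet has size at least $2R$.

\begin{prp}\label{prp:ripe}
The following hold uniformly over initial states with
$U\le An^{1-\kappa}$.
\begin{enumerate}
\item $\PP(T^*\le n^3)\le e^{-n^c}$. Before $T^*$ the living droplets have
total mass $mn+o(n)$, and
\begin{equation}\label{eq:cj}
 |c_j-q_j|\lesssim n^{-\kappa/2}\quad\text{for }j\le N.
\end{equation}
\item $\PP(K(t)>k,\ t<T^*)\lesssim(n/k)^\nu\,t^{-1}\log n$ for $k\ge1$,
$t>0$.
\item $\PP\big(K((1+\e)t_n)=1\big)\to1$ for every $\e>0$.
\end{enumerate}
\end{prp}

Once a single droplet is left, equilibrium follows in a time $o(t_n)$.

\begin{prp}\label{prp:last}
Let $T:=n^{1-\alpha+\gamma/2}$. There are a constant $i_0$ and measures
$\Pi_n$ on $\Omega$ such that
\[
 \frac1T\int_{i_0T}^{(i_0+1)T}\|P_t-\Pi_n\|_{\ell^1}\,dt\to0,
\]
uniformly over initial states with $U\le2n^{1-\kappa}$ and exactly one
cluster of size at least $2r$. Outside a set of $\Pi_n$-measure $o(1)$,
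there is one cluster of size $mn+o(n)$ and the others have size
$O((\log n)^{1/(1-\gamma)})$.
\end{prp}

Proposition \ref{prp:sat} uses entropy production together with a bound on
the growth of clusters, an idea that goes back to \cite{JN03,C07} for the
deterministic equations. Our lower bounds on $D$ are instances of the
Donsker-Varadhan variational formula. The core of the paper is Proposition
\ref{prp:ripe}. It rests on a microscopic form of the spreading of
characteristics in the Lifshitz-Slyozov equation (see \cite{NP99}). The
logarithm in $t_n$ is the familiar exit time from an unstable point under
small noise \cite{K81}, that point being two equal droplets. The upper
bound on sizes in Theorem \ref{thm:LS} uses a dissipation inequality of
the kind introduced by Kohn and Otto \cite{KO02}.

\subsection{Proof of Proposition \ref{prp:sat}}

\begin{lem}\label{lem:line}
Let $p_i,f_i,g_i\ge0$ be indexed by an interval of integers, with $p$
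finitely supported, $g=0$ at the left end and $f=0$ at the right end, if
there is one. If $g_{i+1}\le g_i+\delta$ and $f_{i-1}\le f_i+\delta$ for
some $\delta\ge0$, then
\[
 \sum p_i(\sqrt{f_i}-\sqrt{g_i})^2\le
 2\sum\big(\sqrt{p_if_i}-\sqrt{p_{i+1}g_{i+1}}\big)^2+6\delta\sum p_i .
\]
\end{lem}

\begin{proof}
Expand the first sum on the right and use
$2\sqrt{p_ip_{i+1}}\le p_i+p_{i+1}$. That sum is then at least
\[
 \sum p_i\Big(f_i+g_i-2\sqrt{(f_i+\delta)(g_i+\delta)}\Big)
 =\sum p_i\Big[\big(\sqrt{f_i+\delta}-\sqrt{g_i+\delta}\big)^2-2\delta\Big].
\]
Finally, $(\sqrt f-\sqrt g)^2\le2(\sqrt{f+\delta}-\sqrt{g+\delta})^2+2\delta$.
\end{proof}

The next inequality controls the free energy by its dissipation, up to the
surface energy of the large clusters.

\begin{lem}\label{lem:key}
There is $R_0$ such that for all integers $R\ge R_0$, all $X\ge1$ and all
laws $P$,
\begin{multline*}
 \E_PU\lesssim(R^6+X^{1-\alpha})D(P)+\E_PS
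 +nP\Big(\sum_{k>X}kc_k>\frac m4\Big)\\
 +R^7+R\log n+ne^{-cR^{1-\gamma}},
\end{multline*}
where $S:=\sum_{k>R/2}k^{1-\gamma}\eta_k$.
\end{lem}

\begin{proof}
Write $z:=c_1$ and
$d^2:=\sum_{k<4R}(\sqrt{zc_k}-\sqrt{\beta_kc_{k+1}})^2$.

\emph{Step 1: the vapor is nearly balanced.} Apply Lemma \ref{lem:line}
along each line of states connected by the reaction
$(1)+(k)\leftrightarrow(k+1)$, with $f,g$ its forward and backward rates
and $\delta=Ca_{1k}$. These rates are $na_{1k}zc_k$ and
$na_{1k}\beta_kc_{k+1}$. For $k=1$ there is a factor $\frac12$ and an
error $O(1)$ in $f$, which changes $\sqrt f$ by $O(1)$. Dividing by
$a_{1k}\ge c$ and summing over $k$,
\begin{equation}\label{eq:d}
 n\,\E_Pd^2\lesssim D(P)+R .
\end{equation}

\emph{Step 2: the shape of a nearly balanced vapor.} For $j<4R$ we have
$|\sqrt{c_{j+1}}-\sqrt{z/\beta_j}\sqrt{c_j}|\lesssim d$. Let $2\le k\le R$.
If $z\le\beta_{k-1}$, all the factors $z/\beta_j$ with $j<k$ are at most
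one, and iteration from $j=1$ gives
\begin{equation}\label{eq:fw}
 |\sqrt{c_k}-\sqrt{Q_kz^k}|\lesssim Rd .
\end{equation}
If $z>\beta_{k-1}$ we iterate backwards from $j=4R$. All the factors
$\beta_j/z$ with $j\ge k$ are at most one, and those with $2R\le j<4R$ are
at most $\beta_{2R}/\beta_R\le1-cR^{-\gamma}$. Hence
\begin{equation}\label{eq:bw}
 \sqrt{c_k}\lesssim\e_R:=Rd+e^{-cR^{1-\gamma}} .
\end{equation}
In both cases, and trivially for $k=1$,
\begin{equation}\label{eq:shape}
 |\sqrt{c_k}-\sqrt{q_k}|\lesssim
 ke^{-ck^{1-\gamma}}|\sqrt z-\sqrt{z_s}|+\e_R .
\end{equation}
In the first case this follows from \eqref{eq:q} and the mean value theorem
in the variable $\sqrt z$. In the second it follows from
$\sqrt z-\sqrt{z_s}\gtrsim1/k$. We now use \eqref{eq:poi} for the terms
$k\le R$ of $U$, and the bound stated after \eqref{eq:poi} for the others:
\begin{equation}\label{eq:Ubound}
 U\lesssim n(\sqrt z-\sqrt{z_s})^2+nR^4d^2+R\log n+ne^{-cR^{1-\gamma}}+S .
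\end{equation}

We claim that, for $R_0$ large,
\begin{equation}\label{eq:excess}
 d\le R^{-3}\quad\Longrightarrow\quad\sum_{k>R}kc_k\ge m/2 .
\end{equation}
By \eqref{eq:fw} if $z\le z_s$, and by \eqref{eq:shape} otherwise,
\[
 \Big(\sum_{k\le R}kc_k\Big)^{1/2}\le\sqrt{\rho_s}
 +C(\sqrt z-\sqrt{z_s})_++CR\e_R ,
\]
and $R\e_R$ is small for large $R$. So it suffices to show that
$z\le\beta_{k_0-1}$, where $k_0$ is a large fixed integer. If this fails,
\eqref{eq:bw} gives $\sqrt{c_{k_0}}\lesssim\e_R$. On the other hand,
$k_0-1$ forward steps give $\sqrt{c_{k_0}}\ge\sqrt{q_{k_0}}-C_{k_0}d$. For
large $R$ these are incompatible, which proves \eqref{eq:excess}.

\emph{Step 3: the large clusters fix $z$.} Put
$\chi_k:=(\min\{k,X\}-R/2)_+$ and $W:=\sum\chi_k\eta_k$. Multiply each term
of $D$ coming from the reaction $(1)+(k)\leftrightarrow(k+1)$ by
$\chi_k/a_{1k}\lesssim X^{1-\alpha}$. Then apply
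\[
 (\sqrt x-\sqrt y)^2\ge x(1-v)+y(1-1/v),
\]
where $x$ is the flux of attachments and $v=\sqrt{z_s/z}$ is evaluated
before the attachment. Summing,
\begin{multline*}
 CX^{1-\alpha}D(P)\ge\E_P\Big[(z-\sqrt{zz_s})\,W\\
 +\Big(1-\sqrt{(z+1/n)/z_s}\Big)\sum_k\chi_{k-1}\beta_{k-1}\eta_k\Big].
\end{multline*}
The last sum is $z_sW+O(S)$. The expression in brackets is therefore
\[
 W(\sqrt z-\sqrt{z_s})^2-W\sqrt{z_s}\big(\sqrt{z+1/n}-\sqrt z\big)+O(S).
\]
The middle term is $O(1)$ if $z\ge z_s/4$, and otherwise it is at most half
the first in absolute value. Thus
\[
 \E_P\big[W(\sqrt z-\sqrt{z_s})^2\big]\lesssim X^{1-\alpha}D(P)+\E_PS+1 .
\]
By \eqref{eq:excess}, $W\ge mn/8$ unless $d>R^{-3}$ or
$\sum_{k>X}kc_k>m/4$. Since $P(d>R^{-3})\le R^6\E_Pd^2$, the lemma follows
from \eqref{eq:d} and \eqref{eq:Ubound}.
\end{proof}

To prove the proposition, introduce
\[
 s(x):=\frac{x^{1-\alpha}}{1-\alpha},\qquad Z:=\sum_ke^{s(k)}\eta_k .
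\]
A cluster of size $k$ absorbs a smaller or equal one at rate
$O(k^\alpha)$, which increases $Z$ by $O(k^{-\alpha}e^{s(k)})$ at most. It
splits at rate $O(k^\alpha)$, which increases $Z$ by $O(1)$ at most. Hence
$\cL Z\lesssim Z$ and
\begin{equation}\label{eq:Z}
 \E Z(\eta(t))\le Me^{s(X_0)+Ct}.
\end{equation}
Put $\tau:=X_0^{1-\alpha}$ and $u:=t+\tau$. Apply Lemma \ref{lem:key} to
$P_t$, with
\[
 X^{1-\alpha}=C'u,\qquad
 R=\max\big\{R_0,\lfloor\min\{u,n\}^{1/10}\rfloor\big\}.
\]
For $C'$ large, \eqref{eq:Z} bounds the probability in the lemma by
$Ce^{-u}$. Also $S\lesssim nR^{-\gamma}$. Therefore
\[
 \Phi(P_t)\lesssim uD(P_t)+nu^{-\gamma/10}+n^{1-\gamma/10}.
\]
By \eqref{eq:H} there is $c\in(0,\gamma/10)$ with
\[
 \frac{d}{dt}\Phi(P_t)\le-\frac cu
 \Big(\Phi(P_t)-Cnu^{-\gamma/10}-Cn^{1-\gamma/10}\Big).
\]
As $\Phi(P_0)\lesssim n$ and $\tau\ge1$, integration gives
$\Phi(P_t)\lesssim n(\tau/u)^c+n^{1-\gamma/10}$. The proposition follows
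from \eqref{eq:H}.\qed

\subsection{Proof of Proposition \ref{prp:ripe}}

\paragraph{The motion of one cluster.}
If $U\le4n^{1-\kappa}$, then \eqref{eq:U} gives \eqref{eq:cj}. By the
Cauchy-Schwarz inequality it also gives
$\sum_{k\le4r}k|c_k-q_k|\lesssim\sqrt r\,n^{-\kappa/2}=o(1)$. This proves
the assertions of part 1 about times before $T^*$.

In such a state consider a cluster of size $x\ge r$. For each $j\le N$ it
jumps to $x+j$ at rate $a_{jx}c_j$, and to $x-j$ at rate
$a_{j,x-j}q_jq_{x-j}/q_x$. Thus $s(x)$ has jumps of size
$\asymp x^{-\alpha}$, and the sum of their squares weighted by their rates
is $\asymp x^{-\alpha}$. With $u_j(x):=a_{jx}(s(x+j)-s(x))$, the drift of
$s(x)$ is
\begin{multline*}
 \mu(x)=\sum_{j\le N}\Big[(c_j-q_j)u_j(x)+q_j\big(u_j(x)-u_j(x-j)\big)\\
 -q_ju_j(x-j)\Big(\frac{q_{x-j}}{q_x}-1\Big)\Big].
\end{multline*}
By Hypothesis \ref{hyp:a}, $u_j(x)\to j\bar a_j$, the first differences of
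$u_j$ are $O(x^{-1-\gamma})$, and its second differences are
$o(x^{-1-\gamma})$. By Hypothesis \ref{hyp:beta}, the quantity
$q_{x-j}/q_x-1=\prod_{i=1}^j(\beta_{x-i}/z_s)-1$ is asymptotic to
$j\sigma x^{-\gamma}$, and its first difference to
$-j\gamma\sigma x^{-1-\gamma}$. Using \eqref{eq:cj} we obtain, uniformly
for $x\ge r$,
\begin{align}
 \mu(x)&=-(1+o(1))\,\sigma Bx^{-\gamma}+O(n^{-\kappa/2}),\label{eq:mu}\\
 \mu(x+1)-\mu(x)&=(1+o(1))\,\gamma\sigma Bx^{-1-\gamma}.\label{eq:dmu}
\end{align}
For large droplets the error in \eqref{eq:mu}, which is due to the vapor,
may far exceed the main term. The point of the variable $s$ is that this
error has disappeared from \eqref{eq:dmu}. We also note that, by Taylor's
formula, for $0<\vartheta\le x^\alpha$,
\begin{equation}\label{eq:exp}
 \cL e^{\vartheta s(x)}\le
 \big(\vartheta\mu(x)+C\vartheta^2x^{-\alpha}\big)e^{\vartheta s(x)} .
\end{equation}

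\paragraph{Proof of part 1.}
Let $E:=\{U>2An^{1-\kappa}\}$. The stationary chain visits $E$ before time
$n^3$ with probability at most $Cn^4\pi(E)$. For our initial state the
probability is therefore at most
\[
 Cn^4\pi(E)/\pi(\eta(0))\le Cn^4|\Omega|e^{-An^{1-\kappa}}\le e^{-n^c}.
\]
Outside $E$, \eqref{eq:mu} gives $\mu(x)\le-cR^{-\gamma}$ for $R<x<2R$.
With $\vartheta=c'R^{\alpha-\gamma}$ and $c'$ small, the right side of
\eqref{eq:exp} is negative in this range. A cluster that crosses the level
$R$ upwards lands at a size at most $R+N$. By optional stopping, it reaches
$2R$ before returning to $[1,R]$, and before the chain visits $E$, with
probability at most
\[
 e^{-\vartheta(s(2R)-s(R+N))}\le e^{-cR^{1-\gamma}}.
\]
The expected number of such crossings up to time $n^3$ is $O(n^4)$. Part 1
follows.

\paragraph{The motion of two droplets.}
From now on all processes are stopped at $T^*$. Take two living droplets.
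Let $\Delta$ be the signed difference of their values of $s$, and let
$x\le y$ be their sizes. They never jump together. The jumps of $\Delta$
are $O(x^{-\alpha})$, and the sum $v$ of their squares weighted by their
rates satisfies $v\asymp x^{-\alpha}$. By \eqref{eq:dmu} the drift of
$\Delta$ is $\bar\lambda\Delta$, where
\begin{equation}\label{eq:lam}
 \bar\lambda=(1+o(1))\frac{\int_x^y\lambda(u)u^{-\alpha}du}
 {\int_x^yu^{-\alpha}du},\qquad\lambda(u):=\gamma\sigma Bu^{-\nu},
\end{equation}
the quotient being $\lambda(x)$ if $x=y$. The functions $\lambda$ and
$u^{-\alpha}$ are nonincreasing, and $\lambda$ is convex. By the
inequalities of Chebyshev and Jensen the quotient is at least
$\lambda(\frac{x+y}2)$. Since $x+y\le mn+o(n)$,
\begin{equation}\label{eq:Lam}
 \bar\lambda\ge(1-o(1))\Lambda,\qquad\Lambda:=\lambda(mn/2).
\end{equation}
Observe that $\Lambda t_n=\frac{1-\gamma}2\log n$.

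Put $w(y):=y^{(1+\gamma-2\alpha)/2}$, a nondecreasing function by
Hypothesis \ref{hyp:a}. The jumps of $\Delta$ are $o(w(r))$: for
$\alpha>0$ they tend to zero, and for $\alpha=0$ we have $w(r)\to\infty$.
Evaluating \eqref{eq:lam} gives
$\bar\lambda\gtrsim x^{-\gamma}y^{\alpha-1}$, so that
$v/\bar\lambda\lesssim x^{\gamma-\alpha}y^{1-\alpha}$. If $y>2x$ then
$|\Delta|\gtrsim y^{1-\alpha}$ and
$v/(\bar\lambda\Delta^2)\lesssim x^{\gamma-1}$. Hence
\begin{equation}\label{eq:v}
 v\lesssim\bar\lambda\,w(y)^2\quad\text{if }y\le2x,\qquad
 v=o(\bar\lambda\Delta^2)\quad\text{if }y>2x .
\end{equation}

\paragraph{Proof of part 2.}
Let $\bar x\ge r$ and $h^2:=A_1w(\bar x)^2$, with $A_1$ a large constant,
and put $f:=\log(\Delta^2+h^2)$. The jumps of $\Delta$ are $o(h)$, so
Taylor's formula gives
\[
 \cL f=\frac1{\Delta^2+h^2}\Big[2\bar\lambda\Delta^2
 +v\Big(\frac{h^2-\Delta^2}{h^2+\Delta^2}+o(1)\Big)\Big].
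\]
There are three cases.
\begin{itemize}
\item If $\Delta^2\le h^2/2$, then $\cL f\gtrsim x^{-\alpha}/h^2$.
\item If $\Delta^2>h^2/2$, and either $y\le\bar x$ or $y>2x$, then
\eqref{eq:v} gives $v\le\bar\lambda\Delta^2/2$ for $A_1$ large. So
$\cL f\ge\bar\lambda/3\gtrsim y^{-\nu}$.
\item Otherwise $x>\bar x/2$, and
$\cL f\ge-2v/h^2\ge-C\bar x^{-\alpha}/h^2$.
\end{itemize}
Since $\bar x^{-\alpha}/h^2=\bar x^{-\nu}/A_1$, there are constants
$c_*,C_*>0$ with
\begin{equation}\label{eq:f}
 \cL f\ge c_*\bar x^{-\nu}\quad\text{if }y\le\bar x,\qquad
 \cL f\ge-C_*\bar x^{-\nu}\quad\text{always.}
\end{equation}

Let $k\ge1$ be an integer, and suppose that at some stopping time
$k<K\le2k$. Choose $\bar x:=A_2M/k$ with $A_2$ a large constant; then
$\bar x\ge r$ because $k<M/r$. At any time at most $k/A_2$ droplets exceed
$\bar x$. As long as $K>k$, the proportion of living pairs that contain one
of them is at most $2/A_2$. Sum $f$ over the pairs alive at the stopping
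time, freezing each term when a member of its pair dies. By \eqref{eq:f},
for $A_2$ large this sum has drift $\gtrsim k^2\bar x^{-\nu}$ as long as
$K>k$. Its total range is $O(k^2\log n)$. By Dynkin's formula, the expected
time until $K\le k$, or until $T^*$, is $\lesssim(n/k)^\nu\log n$.

Add these bounds for $k,2k,4k,\dots$. The same estimate then holds from
time $0$, whatever $K(0)$ is, and Markov's inequality gives part 2.

\paragraph{Proof of part 3.}
Let $0<\e<1/2$. By parts 1 and 2, $K(\e t_n)\le k_0$ with probability at
least $1-C/(\e k_0^\nu)-o(1)$. It is thus enough to show, for each pair
alive at time $\e t_n$, that the conditional probability that both members
are alive at time $(1+4\e)t_n<T^*$ tends to zero.

Put $w:=w(n)$ and let $A_3$ be large. We have
$\cL\Delta^2=2\bar\lambda\Delta^2+v\gtrsim n^{-\alpha}$. So the expected
time until $|\Delta|\ge A_3w$, or a death, or $T^*$, is
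$\lesssim A_3^2w^2n^\alpha=A_3^2n^\nu=o(t_n)$. With probability $1-o(1)$
this takes less than $\e t_n$.

Suppose that $|\Delta|\ge A_3w$ has been reached, and reset the clock.
While $|\Delta|\ge\sqrt{A_3}\,w$, we get from \eqref{eq:v} and
\eqref{eq:Lam} that
\[
 \cL|\Delta|^{-1}\le\Big(-\bar\lambda+\frac{Cv}{\Delta^2}\Big)|\Delta|^{-1}
 \le-(1-\e)\Lambda|\Delta|^{-1},
\]
provided $A_3$ is large. Hence $e^{(1-\e)\Lambda t}|\Delta|^{-1}$ is a
supermartingale when stopped at a death, at $T^*$, or when
$|\Delta|<\sqrt{A_3}\,w$. The last of these occurs first with probability
at most $A_3^{-1/2}$. Since $|\Delta|\le s(M)$, the probability that none
has occurred by time $t=(1+2\e)t_n$ is at most
\[
 e^{-(1-\e)\Lambda t}\,\frac{s(M)}{A_3w}
 \lesssim n^{\frac{1-\gamma}2\left(1-(1-\e)(1+2\e)\right)}\to0 .
\]
Let $n\to\infty$, then $A_3\to\infty$, then $k_0\to\infty$. This shows that
$K((1+4\e)t_n)\le1$ with probability tending to one. As $K$ is
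nonincreasing and is positive before $T^*$, part 3 follows.\qed

\subsection{Proof of Proposition \ref{prp:last}}

In this subsection $R:=4r\lesssim n^{\gamma/80}$. Let $G$ be the set of
states with exactly one cluster larger than $R$, whose size $X$ is at least
$mn/2$. Part 1 of Proposition \ref{prp:ripe}, with $A=2$, gives
\begin{equation}\label{eq:Gc}
 P_t(G^c)\le e^{-n^c}\quad\text{for }t\le n^3 .
\end{equation}
A state of $G$ is determined by its vapor $\xi=(\eta_1,\dots,\eta_R)$,
because $X=M-\sum k\xi_k$. We regard $G$ as a subset of $\mathbb{N}_0^R$.

\paragraph{The candidate equilibrium.}
On the integers of $[mn/2,M]$, the function
$X\mapsto X+n\sum_{k\le R}kQ_k\beta_X^k$ equals $X+\rho_sn+o(n)$ and has
increments $1+O(n^{-\gamma})$. So at some $X^*=mn+o(n)$ it differs from $M$
by at most $2$. Put $z^*:=\beta_{X^*}$ and $\xi_k^*:=nQ_k(z^*)^k$. Let $\Pi$
be the product of the Poisson laws with means $\xi^*_1,\dots,\xi_R^*$, and
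$\Pi_n$ its restriction to $G$. We have $\xi_k^*\asymp nq_k$, so
$\sum k\xi_k$ has variance $O(n)$ under $\Pi$. This and \eqref{eq:q} give
the last assertion of the proposition.

Let $Y:=\sum_{k\le R}(\sqrt{\xi_k}-\sqrt{\xi_k^*})^2$. On $G$, the
Cauchy-Schwarz inequality and \eqref{eq:poi} give
\begin{equation}\label{eq:Y}
 (X-X^*)^2\lesssim nR^3Y+1,\qquad Y\le-\log\Pi\lesssim RY+R\log n .
\end{equation}
Also on $G$ we have $\varpi=Z_n\Pi e^{g(X)}$, where $Z_n$ is a constant,
$g(X^*)=0$ and $g(X+1)-g(X)=\log(z^*/\beta_X)$. Therefore
\[
 0\le g(X)\lesssim n^{-1-\gamma}(X-X^*)^2,\qquad\text{and so}\quad g\le Y+1 .
\]
In particular $\Pi\le\varpi/Z_n\le e$ on $G$, and $|\log Z_n|\lesssim n^2$.
Define
\[
 H(t):=\Phi(P_t)+\log Z_n+C_1R\log n .
\]
We have $|G|\le(M+1)^R$, and by \eqref{eq:Gc} the states outside $G$
contribute $o(1)$ to $\sum P_t\log(P_tZ_n/\varpi)$. For $C_1$ large it
follows that
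\begin{equation}\label{eq:Ht}
 0\le H(t)\lesssim R\,\E[Y;G]+R^2\quad\text{for }t\le n^3 .
\end{equation}

\paragraph{Comparison of dissipations.}
Fix $t\le n^3$ and write $D=D(P_t)$. Let $\psi:=\sqrt{P_t}$ on $G$ and
$\psi:=0$ on the rest of $\mathbb{N}_0^R$. On $\ell^2(\mathbb{N}_0^R)$
consider the commuting operators
\[
 (J_k\phi)(\xi):=\sqrt{\xi_k+1}\,\phi(\xi+\delta_k),
\]
where $\delta_k$ is the $k$-th unit vector, and put
\[
 e_k:=\big\|\big(J_k-\sqrt{\xi_k^*}\big)\psi\big\|,\qquad
 \cN:=\sum_{k\le R}e_k^2 .
\]
Lemma \ref{lem:line}, with $f_i=\xi_k^*$ and $g_i=i$, gives
\begin{equation}\label{eq:EY}
 \E[Y;G]\le2\cN+6R .
\end{equation}

The terms of $D$ for the reaction $(1)+(k)\leftrightarrow(k+1)$ with $k<R$,
which does not change $X$, give
\[
 \big\|n^{-1/2}J_1J_k\psi-\sqrt{\beta_k}J_{k+1}\psi\big\|^2\lesssim D .
\]
Since $\xi_1^*=nz^*$ and $\beta_k\xi^*_{k+1}=z^*\xi^*_k$,
\begin{multline*}
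 \sqrt{\beta_k}\big(J_{k+1}-\sqrt{\xi^*_{k+1}}\big)\psi
 =\big(\sqrt{\beta_k}J_{k+1}-n^{-1/2}J_1J_k\big)\psi\\
 +n^{-1/2}J_k\big(J_1-\sqrt{\xi_1^*}\big)\psi
 +\sqrt{z^*}\big(J_k-\sqrt{\xi_k^*}\big)\psi .
\end{multline*}
Now $z^*\le\beta_k$, and $\|J_k\phi\|\le\sqrt M\|\phi\|$ for $\phi$
supported in $\{\xi_k\le M\}$. Hence $e_{k+1}\le e_k+C\sqrt D+Ce_1$, and
\begin{equation}\label{eq:N1}
 \cN\lesssim R^3(D+e_1^2).
\end{equation}

To estimate $e_1$ we use the exchange of a monomer with the large cluster,
whose coefficient is $a_{1,X-1}\gtrsim n^\alpha$. These terms of $D$ give
\[
 \big\|n^{-1/2}J_1\psi-\sqrt{\beta_{X-1}}\,\psi\big\|^2
 \lesssim n^{-\alpha}D+P_t(G^c),
\]
where the last term accounts for the transitions that leave $G$. Moreover
$|\beta_{X-1}-z^*|\lesssim n^{-1-\gamma}(|X-X^*|+1)$. So \eqref{eq:Gc},
\eqref{eq:Y} and \eqref{eq:EY} yield
\[
 e_1^2\lesssim n^{1-\alpha}D+n^{-2\gamma}R^3(\cN+R).
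\]
Insert this in \eqref{eq:N1}. As $R^7n^{-2\gamma}\to0$, the term in $\cN$
on the right can be absorbed, and
\begin{equation}\label{eq:N}
 \cN\lesssim R^3n^{1-\alpha}D(P_t)+o(1).
\end{equation}

\paragraph{Conclusion.}
By \eqref{eq:H} and $H\ge0$, the mean of $D(P_t)$ over $[iT,(i+1)T]$ is at
most $H(iT)/T$. Since $H$ is nonincreasing, \eqref{eq:Ht}, \eqref{eq:EY}
and \eqref{eq:N} give
\[
 H((i+1)T)\lesssim R^4n^{-\gamma/2}H(iT)+R^2
 \lesssim n^{-\gamma/4}H(iT)+R^2 .
\]
As $H(0)\lesssim n^2$, we get $H(i_0T)\lesssim R^2$ with
$i_0:=\lceil8/\gamma\rceil$. By \eqref{eq:N}, the mean of $\cN$ over the
next interval is $\lesssim R^5n^{-\gamma/2}+o(1)$, which tends to zero.

Finally we use the classical Poincar\'e inequality for a product of Poisson
laws,
\[
 \mathrm{Var}_\Pi F\le\sum_k\xi_k^*\,\E_\Pi\big(F(\xi+\delta_k)-F(\xi)\big)^2 .
\]
For $F=\psi/\sqrt\Pi$ it reads
$P_t(G)-\langle\psi,\sqrt\Pi\rangle^2\le\cN$. Hence
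$\|\psi-\sqrt\Pi\|^2\le2\cN+2P_t(G^c)$. Since
$\|P_t-\Pi_n\|_{\ell^1}\le2\|\psi-\sqrt\Pi\|+P_t(G^c)$, the proposition is
proved.\qed

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take any initial state, and $T$ as in Proposition \ref{prp:last}. Since
$X_0\le M$, Proposition \ref{prp:sat} and Markov's inequality show that, for
$\kappa$ small enough, $U(\eta(T))\le n^{1-\kappa}$ with probability
$1-o(1)$. Apply Proposition \ref{prp:ripe} from time $T$, with $A=1$. At
time $t':=T+(1+\e/2)t_n$ the state satisfies the assumptions of Proposition
\ref{prp:last} with probability $1-o(1)$. By the Markov property, the mean
of $\|P_t-\Pi_n\|_{\ell^1}$ over
\[
 I:=[t'+i_0T,\ t'+(i_0+1)T]
\]
tends to zero, uniformly in the initial state.

Averaging over an initial state with law $\pi$ gives
$\|\pi-\Pi_n\|_{\ell^1}\to0$. Consequently, for each initial state,
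$\|P_t-\pi\|_{\TV}$ is uniformly $o(1)$ at some time in $I$, and then at
all later times, as this distance is nonincreasing. Since $T=o(t_n)$, the
interval $I$ ends before $(1+\e)t_n$. Together with the description of
$\Pi_n$, this proves part 1.

For part 2, start with $\lfloor nq_k\rfloor$ clusters of each size $k$, and
divide the remaining mass into two clusters whose sizes differ by at most
one. By \eqref{eq:q} and \eqref{eq:poi}, the first group has sizes bounded
by a power of $\log n$, and $U\lesssim n^{1-\gamma}$. So Proposition
\ref{prp:ripe} applies with $A=1$, and there are exactly two droplets.

Let $\delta>0$ be small and let $T'$ be the first time at which
$|\Delta|\ge\delta n^{1-\alpha}$. Before $T'\wedge T^*$ both droplets have
size $(\frac m2+O(\delta)+o(1))n$. By \eqref{eq:lam}, for $\delta$ small we
then have $\bar\lambda\le(1+\e)\Lambda$. Also
$v\lesssim n^{-\alpha}\asymp\Lambda w(n)^2$. Therefore
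\[
 \cL\big(\Delta^2+Cw(n)^2\big)\le2(1+\e)\Lambda\big(\Delta^2+Cw(n)^2\big).
\]
Initially $|\Delta|\lesssim w(n)$. Optional stopping gives, for
$t=(1-\e)t_n$,
\[
 \PP(T'\le t,\ T'<T^*)\lesssim
 \frac{w(n)^2e^{2(1+\e)\Lambda t}}{\delta^2n^{2-2\alpha}}
 =\delta^{-2}n^{-(1-\gamma)\e^2}\to0 .
\]
So both droplets stay above $mn/3$ up to time $t$ with probability tending
to one. By part 1, the $\pi$-probability of having two such clusters tends
to zero. Hence $d_n(t)\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LS}]
Part 1 follows from Proposition \ref{prp:sat} and \eqref{eq:U}.

For part 2 choose $\e>0$ with $3\e<\theta(1-\alpha)/\nu$. By Proposition
\ref{prp:sat} and \eqref{eq:Z}, there is a small $\kappa\le\e$ such that,
with probability $1-o(1)$, the state at time $n^{2\e}$ has
$U\le n^{1-\kappa}$ and no cluster with $s(x)>Cn^{2\e}$. We restart the
process from such a state and use Proposition \ref{prp:ripe} with $A=1$.
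The shift of time by $n^{2\e}=o(t)$ only changes constants.

\emph{The droplets are not too small.} For $1\le u\le n^\nu$ put
$k_u:=n(u^{-1}\log n)^{1/\nu}\ge1$. By Proposition \ref{prp:ripe},
\begin{equation}\label{eq:tail}
 \PP(K(u)>k)\lesssim(k_u/k)^\nu+e^{-n^c}\quad(k\ge1).
\end{equation}
With probability $1-o(1)$, then, $K(t)\le k_t(\log n)^{1/(2\nu)}$. In that
case the living droplets of size below $t^{1/\nu}/L_n$ have total mass at
most $n(\log n)^{3/(2\nu)}/L_n=o(n)$. Before $T^*$ the living droplets have
total mass $mn+o(n)$, and all other clusters are smaller than
$2r<t^{1/\nu}/L_n$. It remains to show that the mass above $t^{1/\nu}L_n$ is
$o(n)$.

\emph{Decay of the free energy.} Take $\vartheta=n^{-\kappa/2}$ in
\eqref{eq:exp}. By \eqref{eq:mu}, the sum of
$\exp(\vartheta s(x)-C\vartheta^2u)$ over the living droplets is a
supermartingale in the time $u$, up to $T^*$. So outside an event of
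probability $n^{-2}$, no cluster at time $u\le n^\nu$ is larger than $X$,
where
\[
 X^{1-\alpha}:=C\big(n^{2\e}+un^{-\kappa/2}\big).
\]
Apply Lemma \ref{lem:key} to $P_u$, with this $X$ and $R=4r$. Before $T^*$
the clusters counted in $S$ are living droplets, and H\"older's inequality
gives $S\le K^\gamma M^{1-\gamma}$. Since $\nu>\gamma$, \eqref{eq:tail}
implies $\E K(u)^\gamma\lesssim k_u^\gamma$. The terms $R^7+R\log n$ are
$O(n^{1-\gamma})$. Thus, for $n^{3\e}\le u\le n^\nu$,
\[
 \Phi(P_u)\lesssim un^{-\kappa/2}D(P_u)+n(u^{-1}\log n)^{\gamma/\nu}.
\]
Combine this with \eqref{eq:H} and integrate over $[u/2,u]$. The value at
$u/2$, which is $O(n)$, is damped by a factor $\exp(-cn^{\kappa/2})$, so
\begin{equation}\label{eq:decay}
 \Phi(P_u)\lesssim n(u^{-1}\log n)^{\gamma/\nu}
 \quad\text{for }2n^{3\e}\le u\le n^\nu .
\end{equation}

\emph{The droplets are not too large.} Let
$\cM:=\sum k^{2-\alpha}\eta_k$. A reaction whose larger piece has size $k$
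changes $\cM$ by $O(k^{1-\alpha})$, and such reactions occur at rate
$O(k^\alpha)$ per cluster. Hence
$\sum_{\eta'}p(\eta,\eta')(\cM(\eta')-\cM(\eta))^2\lesssim\cM(\eta)$, and by
the Cauchy-Schwarz inequality
\begin{align*}
 \frac{d}{du}\E\cM&=\sum_{\{\eta,\eta'\}}
 \big(P_u(\eta)p(\eta,\eta')-P_u(\eta')p(\eta',\eta)\big)
 \big(\cM(\eta')-\cM(\eta)\big)\\
 &\lesssim D(P_u)^{1/2}(\E\cM)^{1/2}.
\end{align*}
By \eqref{eq:H}, $\sqrt{\E\cM}$ grows by at most
$C\sqrt{(b-a)\Phi(P_a)}$ on any interval $[a,b]$. Initially
$\cM\lesssim n^{1+2\e}$. On $[0,2n^{3\e}]$ we use $\Phi\lesssim n$, and on
the following dyadic intervals we use \eqref{eq:decay}. Since
$1-\gamma/\nu=(1-\alpha)/\nu>0$, the sum is geometric, and
\[
 \E\cM(\eta(t))\lesssim n^{1+3\e}+nt^{(1-\alpha)/\nu}\log n
 \lesssim nt^{(1-\alpha)/\nu}\log n .
\]
The mass in clusters larger than $t^{1/\nu}L_n$ is at most
$\cM\,t^{-(1-\alpha)/\nu}(\log n)^{-2}$. Its expectation is therefore
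$O(n/\log n)$, and the proof is complete.
\end{proof}

\end{document}
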